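\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
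\newcommand{\op}{\mathrm{op}}
\newcommand{\ctr}{\mathrm{ctr}}

\title{Strict comparison and selflessness with many traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A separable, simple, unital, infinite-dimensional C*-algebra is shown to have strict comparison by traces if and only if it carries a selfless unital completely positive map. The trace simplex is arbitrary. When such an algebra is exact and has a trace, a nuclear completely positive map on it is weakly selfless precisely when it is symmetric with respect to every trace.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital C*-algebra and $\phi\colon A\to A$ a completely positive (cp) map. Let $\cS_\phi=C^*(A,s)$ be generated by $A$ and an $A$-valued semicircular element of covariance $\phi$, and let $E\colon\cS_\phi\to A$ be the vacuum expectation. The map $\phi$ is called \emph{selfless} \cite{GJKEPR} if there is a $*$-homomorphism into an ultrapower
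$$
\Xi\colon \cS_\phi\to A^{\cU},\qquad \Xi|_A=\id_A,\qquad \phi^{\cU}\circ\Xi=\phi\circ E.
$$
It is called \emph{weakly selfless} \cite{GR} if the C*-algebra generated by $A$ and an infinite free family of such semicircular elements admits a $*$-homomorphism into some $A^{\cU}$ fixing $A$. Selfless maps are weakly selfless \cite[Theorem~3.8]{GJKEPR}. For a state, selflessness is the notion of \cite{selfless}, which has become a principal tool for proving strict comparison \cite{AGKEP,ozawa}.

Robert \cite{robert} proved that the trace of an infinite-dimensional, simple, unital, monotracial C*-algebra with strict comparison is selfless. Ozawa \cite{ozawa} had shown that every state on a simple purely infinite C*-algebra is selfless. A selfless state leaves room for at most one trace, but a selfless cp map does not impose this restriction. Gould and Robert \cite{GR} showed that a simple C*-algebra with a weakly selfless unital cp (ucp) map has strict comparison by traces. The converse was known for algebras with at most one trace, and for their tensor products with exact algebras \cite[Theorem~5.4]{GJKEPR}. We prove it for all trace simplices.

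\begin{theorem}\label{thm:main}
Let $A$ be a separable, simple, unital, infinite-dimensional C*-algebra. The following are equivalent:
\begin{enumerate}[(i)]
\item $A$ has strict comparison by traces;
\item there is a selfless ucp map $A\to A$;
\item there is a weakly selfless ucp map $A\to A$.
\end{enumerate}
\end{theorem}

Behind this lies a theorem in which the covariance is prescribed. Let $B\subseteq A$ be a unital C*-subalgebra. We call a cp map $\eta\colon B\to B$ \emph{symmetric} if
$$
\tau(\eta(a)b)=\tau(a\eta(b)),\qquad a,b\in B,\ \tau\in T(A).
$$
Then $\tau\circ\eta\le\|\eta\|\tau$, so $\eta$ extends to a normal map on $M_\tau=\pi_\tau(B)''$. We call $\eta$ \emph{tempered} if it is symmetric and nuclear and, for each $\tau\in T(A)$, the positive functional $a\otimes b^{\op}\mapsto\tau(\eta(a)b)$ is continuous on $M_\tau\otimes_{\min}M_\tau^{\op}$. The last condition is automatic when $B$ is exact (Lemma~\ref{lem:tempered}).

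\begin{theorem}\label{thm:cov}
Let $A$ be a simple, unital, infinite-dimensional C*-algebra with $T(A)\neq\varnothing$ and strict comparison by traces, and let $\cU$ be a free ultrafilter over $\N$. Let $B\subseteq A$ be a separable unital C*-subalgebra, and let $s_1,s_2,\ldots$ be free $B$-valued semicircular elements with tempered covariances $\eta_1,\eta_2,\ldots$. Then there is an embedding
$$
\Xi\colon C^*(B,s_1,s_2,\ldots)\to A^{\cU}
$$
fixing $B$ and such that $\tau\circ\Xi=\tau\circ E$ for every limit trace $\tau$.

If $A$ is moreover separable and exact, then a nuclear cp map $A\to A$ is weakly selfless if and only if it is symmetric.
\end{theorem}

Robert's theorem is the case where $T(A)=\{\tau\}$ and $\eta_i=\tau(\cdot)1$. At the opposite extreme, $\eta_i=\id$ gives the following.

\begin{corollary}\label{cor:Z}
Let $A$ be as in the first sentence of Theorem~\ref{thm:cov}, and let $B\subseteq A$ be separable, unital and nuclear. Then $C_r^*(\mathbb F_\infty)$ and the Jiang--Su algebra $\cZ$ embed unitally in $B'\cap A^{\cU}$.
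\end{corollary}

For $B=A$ this is the implication from strict comparison to $\cZ$-stability in the unital Toms--Winter conjecture, which was recently proved in \cite{thiel,EHSSTW} and in \cite{openai}. That implication and Robert's theorem are thus two cases of one statement.

The next corollary was obtained in \cite[Corollary~1.2]{GR} for algebras with a selfless state.

\begin{corollary}\label{cor:tensor}
Let $A$ be separable, simple, unital and infinite-dimensional, with strict comparison by traces, and let $C$ be a unital exact C*-algebra. Then $A\otimes_{\min}C$ is pure, and its lower semicontinuous $2$-quasitraces are traces.
\end{corollary}

We leave two questions open. The theorem of \cite{GR} has a version for non-simple algebras, and we do not prove its converse. We also do not know whether symmetric nuclear maps on non-exact algebras are always tempered. The second question does not affect Theorem~\ref{thm:main}.

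\subsection{Structure of the proof}
There are four parts. Part I embeds $C^*(B,s_1,s_2,\ldots)$ in the uniform tracial ultrapower of $A$. In \cite{robert} this step is supplied by Popa's theorem \cite{popa}, which treats one trace at a time. We instead build the semicircular elements as sums of many small increments, controlling all traces at once. The extreme boundary of $T(A)$ need not be compact, and no form of property $\Gamma$ is available. The incremental method goes back to Popa. The tracial tools in Lemmas~\ref{lem:pi}--\ref{lem:centred} are variants of tools from \cite{thiel,EHSSTW,openai}, and a commutative central limit argument is used in \cite{openai} to obtain uniform property $\Gamma$.

Parts II and III lift the embedding to $A^{\cU}$ and complete the proof of Theorem~\ref{thm:cov}. They adapt the corresponding parts of \cite{robert} to operator-valued covariances, and the idea of correcting a cone lift by a creation operator is taken from there. Part IV constructs tempered ucp maps on $A$ and shows that a generic one, in a suitable family, is selfless.

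\subsection{Use of artificial intelligence}
The arguments and the text of this paper were produced by an AI system. They have not been independently refereed.

\section{Preliminaries}

\subsection{Semicircular families}
Let $B$ be a unital C*-algebra and $\eta=(\eta_i)$ a sequence of cp maps on $B$. Let $\cT_\eta$ be the Toeplitz--Pimsner algebra of the correspondence $\bigoplus_iB\otimes_{\eta_i}B$, acting on its Fock module. It is generated by $B$ and creation operators $\ell_i$ satisfying
\begin{equation}\label{eq:toeplitz}
\ell_i^*b\ell_j=\delta_{ij}\eta_i(b),\qquad b\in B,
\end{equation}
and it is universal for these relations \cite{pimsner,FR}. Let $E\colon\cT_\eta\to B$ be the vacuum expectation. Put $s_i=\ell_i+\ell_i^*$ and $\cS_\eta=C^*(B,s_1,s_2,\ldots)$.

We use three facts from \cite{shl}. First, the vacuum vector is cyclic for $\cS_\eta$. Second, if $\tau$ is a trace on $B$ for which every $\eta_i$ is symmetric, then $\tau\circ E$ is a trace on $\cS_\eta$. By cyclicity, this trace is faithful when $\tau$ is. Third, the expectation of a monomial $u=b_0s_{i_1}b_1\cdots s_{i_d}b_d$ of degree $d$ is a sum over the noncrossing pairings of its letters. Counting pairings with one marked pair gives
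\begin{equation}\label{eq:recursion}
\frac d2\,E(u)=\sum_{u=u_1s_iu_2s_iu_3}E\big(u_1\,\eta_i(E(u_2))\,u_3\big),
\end{equation}
where the sum runs over all pairs of positions in $u$ carrying the same letter.

Suppose that $\eta_i=\psi$ for all $i$ in a set $I$ of $m$ indices, and let $y\in C^*(B,s_j:j\notin I)$. Then $\ell_i^*y\ell_i=\psi(E(y))$ for $i\in I$. The row $(\ell_i)_{i\in I}$ has norm $\|\psi\|^{1/2}$, and the column has norm $(m\|\psi\|)^{1/2}$. Expanding $s_iys_i$, we get
\begin{equation}\label{eq:average}
\Big\|\frac1m\sum_{i\in I}s_iys_i-\psi(E(y))\Big\|\le\frac{3\|\psi\|\|y\|}{\sqrt m}.
\end{equation}

\subsection{Traces and ultrapowers}
A simple unital C*-algebra $A$ has \emph{strict comparison by traces} if $a\precsim b$ whenever $a,b\in M_n(A)_+$, $b\ne0$, and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$. Equivalently, its Cuntz semigroup is almost unperforated and its $2$-quasitraces are traces; see \cite[Section~2.2]{GR}.

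From now until the proof of Theorem~\ref{thm:main}, we fix $A$, $B$ and $\cU$ as in Theorem~\ref{thm:cov}. We write $\hat a(\tau)=\tau(a)$ and $\|a\|_{q,\tau}=\tau(|a|^q)^{1/q}$. Since $T(A)$ is a Choquet simplex, its continuous affine functions have the Riesz interpolation property. Every strictly positive such function equals $\hat a$ for some $a\in A_+$ \cite{CP}.

Let $X$ be the set of limit traces $(a_n)\mapsto\lim_{\cU}\tau_n(a_n)$ on $A^{\cU}$, where $\tau_n\in T(A)$. Put
$$
J=\{a\in A^{\cU}:\tau(a^*a)=0\text{ for all }\tau\in X\},\qquad \cM=A^{\cU}/J,
$$
and let $\pi\colon A^{\cU}\to\cM$ be the quotient map. The ideal $J$ is a $\sigma$-ideal \cite[Proposition~4.6]{KR}. This means that for each separable C*-subalgebra $D\subseteq A^{\cU}$, some positive contraction in $D'\cap J$ acts as a unit on $D\cap J$.

The following approximation property of $T(A)$ is well known.

\begin{lemma}\label{lem:pou}
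For every finite $F\subset A$ and $\epsilon>0$ there are $h_1,\ldots,h_r\in A_+$ with sum $1$ and $\sigma_1,\ldots,\sigma_r\in T(A)$ such that $|\tau(a)-\sum_k\tau(h_k)\sigma_k(a)|<\epsilon$ for all $a\in F$ and $\tau\in T(A)$.
\end{lemma}

\begin{proof}
The tuples $(\sum_k\sigma_k(a)\hat h_k)_{a\in F}$ form a convex set. Every bounded functional on the continuous affine functions is a linear combination of point evaluations. By the Hahn--Banach theorem, it thus suffices to treat finitely many $\tau$. Let $M$ be the von Neumann algebra generated by $A$ in the GNS representation of their average, with centre-valued trace $\ctr$. Choose central projections $p_k$ with sum $1$ and characters $\chi_k$ of the centre such that
$$
\Big\|\ctr(a)-\sum_k\chi_k(\ctr(a))p_k\Big\|<\epsilon,\qquad a\in F.
$$
Put $\sigma_k=\chi_k\circ\ctr|_A$, and use Kaplansky's theorem to approximate $(p_k)$ strongly by positive elements of $A$ with sum $1$.
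\end{proof}

\subsection{Tempered maps}
A cp map on $B$ is \emph{inner} if it has the form $\Gamma(a)=\sum_{k=1}^nc_k^*ac_k$ with $c_k\in B$. Given such an expression, we put $\Gamma^\dagger(a)=\sum_kc_kac_k^*$.

\begin{lemma}\label{lem:tempered}
If $B$ is exact, then every symmetric nuclear cp map on $B$ is tempered. For any $B$, the tempered maps are closed under sums, point-norm limits, and $\eta\mapsto\Gamma^\dagger\eta\Gamma$ for inner $\Gamma$.
\end{lemma}

\begin{proof}
Fix $\tau\in T(A)$. If $\eta$ is nuclear, then $a\otimes b^{\op}\mapsto\tau(\eta(a)b)$ is continuous on $B\otimes_{\min}M_\tau^{\op}$. If $B$ is exact, then it is locally reflexive, so the extension that is normal in the first variable is continuous on $B^{**}\otimes_{\min}M_\tau^{\op}$ \cite[Chapter~9]{BO}. As $M_\tau$ is a direct summand of $B^{**}$, the first claim follows.

Sums are clear. The functional of $\Gamma^\dagger\eta\Gamma$ is that of $\eta$ composed with $\Gamma\otimes\Gamma^{\op}$. For limits, note that a $\tau$-symmetric cp map $\eta$ has norm at most $\|\eta\|$ on $L^2(M_\tau)$, by the Schwarz inequality. Point-norm convergence of such maps therefore gives pointwise convergence of their functionals on $M_\tau\odot M_\tau^{\op}$. A positive min-continuous functional attains its norm at $1$, so the limit is again min-continuous.
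\end{proof}

For $\zeta=\sum_kc_k\otimes d_k\in B\odot B$ and $\sigma\in T(A)$, define cp maps $A\to B$ by
$$
\Lambda_{\zeta,\sigma}(a)=\sum_{k,l}\sigma(c_k^*ac_l)\,d_k^*d_l,\qquad
\Lambda^\dagger_{\zeta,\sigma}(a)=\sum_{k,l}\sigma(d_lad_k^*)\,c_lc_k^*.
$$
They satisfy $\sigma(\Lambda_{\zeta,\sigma}(a)b)=\sigma(a\Lambda^\dagger_{\zeta,\sigma}(b))=\langle a\zeta b,\zeta\rangle$, where the inner product is that of $L^2(A,\sigma)\otimes L^2(A,\sigma)$. By a \emph{field} we mean a family $(\theta_\sigma)_{\sigma\in T(A)}$ of the form
$$
\theta_\sigma=\frac12\sum_{j=1}^m\rho_j(\sigma)\big(\Lambda_{\zeta_j,\sigma}+\Lambda^\dagger_{\zeta_j,\sigma}\big),
$$
where $\rho_j\colon T(A)\to[0,1]$ are arbitrary functions with $\sum_j\rho_j\le1$, and where $\|\theta_\sigma\|\le2$ for all $\sigma$. Each $\theta_\sigma$ is a $\sigma$-symmetric cp map on $A$, so it has norm at most $2$ for $\|\cdot\|_{2,\sigma}$. The ranges of all the $\theta_\sigma$ lie in one finite-dimensional subspace of $B$.

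\begin{lemma}\label{lem:field}
Let $\eta$ be tempered with $\|\eta\|\le1$, let $G\subset B$ be finite, and let $\epsilon>0$. There is a field such that $\|\theta_\sigma(b)-\eta(b)\|_{1,\sigma}<\epsilon$ for all $b\in G$ and $\sigma\in T(A)$.
\end{lemma}

\begin{proof}
Fix $\sigma$. The functional of $\eta$ on $M_\sigma\otimes_{\min}M_\sigma^{\op}$ is a weak* limit of finite sums of vector functionals given by vectors in $B\odot B$. So there is a net of finite sums $\Lambda=\sum_j\Lambda_{\zeta_j,\sigma}$ such that $\Lambda(b)\to\eta(b)$ weakly in $L^1(M_\sigma)$ for all $b\in B$. By symmetry, $\Lambda^\dagger(b)\to\eta(b)$ weakly as well. Taking convex combinations, we find $\Lambda$ such that $\Lambda(b)$ and $\Lambda^\dagger(b)$ are within $\delta$ of $\eta(b)$ in $\|\cdot\|_{1,\sigma}$ for $b\in G\cup\{1\}$. Here $\delta>0$ is as small as we like.

We now use a standard cut-down (cf.\ \cite{AD}). Put $h=\Lambda(1)$, $k=\Lambda^\dagger(1)$, $g(t)=\max(1,t)^{-1/2}$ and $\xi=\bigoplus_j\zeta_j$. Since $\eta(1)\le1$,
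$$
\|\xi-\xi g(h)\|^2=\sigma\big(h(1-g(h))^2\big)\le\sigma((h-1)_+)\le\|h-\eta(1)\|_{1,\sigma}\le\delta,
$$
and likewise $\|\xi-g(k)\xi\|^2\le\delta$. Replace each $\zeta_j$ by $g(k)\zeta_jg(h)$. This changes $\Lambda(b)$ and $\Lambda^\dagger(b)$ by $O(\sqrt\delta\,\|b\|)$ in $\|\cdot\|_{1,\sigma}$, and now $\Lambda(1),\Lambda^\dagger(1)\le1$. For small $\delta$, the map $\frac12(\Lambda+\Lambda^\dagger)$ therefore has norm less than $2$ and satisfies the required estimate at $\sigma$.

With the $\zeta_j$ fixed, both conditions persist when $\sigma$ moves in a neighbourhood. By compactness, $T(A)$ is a disjoint union of finitely many sets $Y$, on each of which one family $(\zeta_j^Y)_j$ works. Let $L$ bound the sizes of these families. The tensors $\sqrt L\,\zeta_j^Y$ with weights $L^{-1}1_Y$ define the required field.
\end{proof}

\subsection{Relative cone lifting}
For a unital inclusion $B\subseteq C$, write
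$$
\cD(B,C)=\{f\in C([0,1],C):f(0)\in B\}.
$$
We use the following case of \cite[Proposition~2.1]{robert}. It applies because $J$ is a $\sigma$-ideal and $B\cap J=0$.

\begin{proposition}\label{prop:cone}
Let $C\subseteq\cM$ be a separable C*-subalgebra containing $B$. There is a unital $*$-homomorphism $\Theta\colon\cD(B,C)\to A^{\cU}$ fixing $B$ and such that $\pi\circ\Theta=\ev_1$.
\end{proposition}

\section{Part I}

Fix tempered maps $\eta_1,\eta_2,\ldots$ on $B$, and write $\cS=\cS_\eta$ and $\cT=\cT_\eta$. After rescaling the $s_i$, we may assume that $\|\eta_i\|\le1$. The goal of this part is the following.

\begin{proposition}\label{prop:tracial}
There is an embedding $\iota\colon\cS\to\cM$ fixing $B$ such that $\tau\circ\iota=\tau\circ E$ for all $\tau\in X$.
\end{proposition}

\subsection{Projections in $\cM$}
For $a\in\cM$ we regard $\hat a$ as a function on $X$. The rounding of traces to ranks in the next proof appears in \cite{openai}; see also \cite{thiel}.

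\begin{lemma}\label{lem:pi}
For $i=1,2$, let $a_i,a_i'\in\cM$ be positive contractions with $a_i'a_i=a_i$. Let $c\in\cM_+$ satisfy $\hat c\le\hat a_1$ and $\hat c\le\hat a_2$. Then there is a partial isometry $w\in\cM$ such that $a_1'w=w=wa_2'$ and $\widehat{w^*w}=\hat c$.
\end{lemma}

\begin{proof}
Both $a_i$ and $a_i'$ are functions of $a_i+a_i'$. They therefore lift to sequences of positive contractions in $A$ with $a_{i,n}'a_{i,n}=a_{i,n}$. Let $(c_n)$ be a positive lift of $c$. Choose $\delta_n>0$ tending to $0$ along $\cU$, with $\hat c_n\le\hat a_{i,n}+\delta_n$ on $T(A)$.

Fix $n$. If $a_{1,n}$ or $a_{2,n}$ is zero, put $w_n=0$. Otherwise, Riesz interpolation gives a strictly positive continuous affine function $g$ on $T(A)$ with $g\le\hat a_{1,n},\hat a_{2,n}$ and $|g-\hat c_n|\le\delta_n$. Write $g=\hat b_0$ with $b_0\in A_+$. By Glimm's halving lemma there is a nonzero $z\in A_+$ with $d_\tau(z)\le\delta_n$ for all $\tau$. Write $1=\sum_jy_j^*zy_j$, and put $b=\sum_jz^{1/2}y_jb_0y_j^*z^{1/2}$. Then $\hat b=g$ and $d_\tau(b)\le\delta_n$. For an integer $N\ge\|b\|$, set
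$$
k=\bigoplus_{j=1}^N\min\big(1,(b-j)_+\big)\in M_N(A).
$$
Integrating against the spectral measure of $b$, and using unnormalized traces on matrices, we get
$$
g(\tau)-\delta_n\le\tau(k)\le d_\tau(k)<g(\tau)\le d_\tau(a_{i,n}).
$$
By strict comparison, $k\precsim a_{i,n}$. So there are rows $v_1,v_2$ with $v_i^*v_i=k':=(k-\delta_n)_+$ and $v_iv_i^*\in\overline{a_{i,n}Aa_{i,n}}$. The contraction $k'$ satisfies $g(\tau)-2\delta_n\le\tau(k')\le d_\tau(k')\le g(\tau)$. It follows that
$$
g(\tau)-2q\delta_n\le\tau(k'^{\,q})\le g(\tau),\qquad q\in\N.
$$
Put $w_n=v_1v_2^*$. Then $a_{1,n}'w_n=w_n=w_na_{2,n}'$ and $\tau((w_n^*w_n)^r)=\tau(k'^{\,2r})$.

The contraction $w=(w_n)\in\cM$ thus satisfies $\tau(w^*w)=\tau((w^*w)^2)=\tau(c)$ for all $\tau\in X$. In particular, $w^*w$ is a projection.
\end{proof}

We say that orthogonal projections $e_1,\ldots,e_m\in\cM$ \emph{$\epsilon$-diagonalize} a set $F\subset\cM$ if there are scalars $\lambda_i(a)$, with $|\lambda_i(a)|\le2\|a\|$, such that
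$$
\sup_{\tau\in X}\Big\|\sum_i\big(e_iae_i-\lambda_i(a)e_i\big)\Big\|_{1,\tau}<\epsilon,\qquad a\in F.
$$
This property is preserved when the $e_i$ are subdivided.

\begin{lemma}\label{lem:diag}
Let $F\subset\cM$ be finite and $\epsilon>0$. Every projection $e\in\cM$ is a sum of orthogonal projections that $\epsilon$-diagonalize $F$.
\end{lemma}

\begin{proof}
By taking real and imaginary parts and subdividing repeatedly, we reduce to a single element $a$ with $0\le a\le e$, for which we shall find $\lambda_i(a)\in[0,1]$. Let $n>1/\epsilon$, and put $g_k=\min(1,(na-k)_+)$ for $0\le k\le n$. Then $g_{k-1}g_k=g_k$ and $\sum_kg_k=na$.

We construct projections $0=P_n\le P_{n-1}\le\cdots\le P_1\le e$ such that $g_{k-1}P_k=P_k$ and $\hat P_k=\hat g_k$. Suppose that $P_{k+1}$ is given. Apply Lemma~\ref{lem:pi} with $a_1=a_2=c=g_k-P_{k+1}$ and $a_1'=a_2'=g_{k-1}-P_{k+1}$. Then $ww^*$ is orthogonal to $P_{k+1}$, and we put $P_k=P_{k+1}+ww^*$.

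Since $P_k\le g_{k-1}$, the element $a-\frac1n\sum_{k\ge1}P_k$ is positive. Its trace is $\tau(g_0)/n\le1/n$. The projections $e-P_1,\,P_1-P_2,\ldots,P_{n-1}$ are therefore as required.
\end{proof}

\begin{lemma}\label{lem:centred}
Let $q\in\cM$ be a projection, $F\subset\cM$ a finite set and $\epsilon>0$. There is a unitary $u\in q\cM q$ such that $\tau(u^2)=0$ and $|\tau(ua)|,|\tau(u^*a)|<\epsilon$ for all $a\in F$ and $\tau\in X$.
\end{lemma}

\begin{proof}
Let $q=\sum_iq_i$ $\epsilon$-diagonalize $F$. By Lemma~\ref{lem:pi}, each $q_i$ is a sum of three projections $q_{i,0},q_{i,1},q_{i,2}$ with equal traces. Let $\omega$ be a primitive cube root of unity, and put $u=\sum_{i,r}\omega^rq_{i,r}$. Then $u$ commutes with the $q_i$, $u^2=u^*$, and $\tau(uq_i)=\tau(u^*q_i)=0$.
\end{proof}

\subsection{Increments}
Consider an element $z$ that is free from a set $F$ with respect to a trace $\sigma$. Its second moments against $F$ involve the products $\sigma(a)\sigma(b)$, which are not affine in $\sigma$. We realize averages of these products instead. Write $\alpha\approx_\epsilon\beta$ for $|\alpha-\beta|<\epsilon$.

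\begin{lemma}\label{lem:z}
Let $\rho_1,\ldots,\rho_m\colon T(A)\to[0,1]$ satisfy $\sum_j\rho_j\le1$. Let $F\subset A$ be finite and $\epsilon>0$. There are contractions $z_1,\ldots,z_m\in A$ and finitely supported probability measures $\mu_\tau$ on $T(A)$ such that, for all $\tau\in T(A)$, $a,b\in F$ and $j,j'$,
\begin{gather*}
\tau(a)\approx_\epsilon\int\sigma(a)\,d\mu_\tau(\sigma),\qquad
\tau(z_ja)\approx_\epsilon0,\qquad
\tau(z_jaz_{j'}b)\approx_\epsilon0,\\
\tau(z_j^*az_{j'}b)\approx_\epsilon\delta_{jj'}\int\rho_j(\sigma)\sigma(a)\sigma(b)\,d\mu_\tau(\sigma).
\end{gather*}
\end{lemma}

\begin{proof}
We may assume that $F$ consists of contractions and that $\delta:=\epsilon/8<1$. Let $1=\sum_ie_i$ $\delta$-diagonalize $F$ in $\cM$, with scalars $\lambda_i(a)$. Lift each $e_i$ to a sequence of positive contractions $e_{i,n}$. Apply Lemma~\ref{lem:pou} to $F\cup\{e_{i,n}\}_i$ with tolerance $1/n$, obtaining $h_{k,n}$ and $\sigma_{k,n}$. Let $\mu_{\tau,n}$ be the measure with mass $\tau(h_{k,n})$ at $\sigma_{k,n}$. Define $c_{jii'}\in\cM_+$ by the sequence
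$$
\sum_k\rho_j(\sigma_{k,n})\,\sigma_{k,n}(e_{i,n})\,\sigma_{k,n}(e_{i',n})\,h_{k,n},\qquad n\in\N.
$$
Then $\sum_{j,i'}\hat c_{jii'}\le\hat e_i$ and $\sum_{j,i}\hat c_{jii'}\le\hat e_{i'}$. Repeated use of Lemma~\ref{lem:pi} gives partial isometries $w_{jii'}\in e_i\cM e_{i'}$ with pairwise orthogonal ranges and pairwise orthogonal supports, such that the support of $w_{jii'}$ has trace $\hat c_{jii'}$. Let $w$ be their sum.

Subdivide the supports of the $w_{jii'}$ into projections $q_1,\ldots,q_L$ that $\delta$-diagonalize $Fw$, with scalars $\lambda_l'$. Using Lemma~\ref{lem:centred}, choose unitaries $u_l\in q_l\cM q_l$ one after another, and put $v_l=wu_l$. We arrange that $\tau(u_l^2)=0$ and that
\begin{equation}\label{eq:cross}
|\tau(v_la)|,\quad|\tau(v_lav_{l'}b)|,\quad|\tau(v_l^*av_{l'}b)|\ <\ \delta/L^2
\qquad(l\ne l',\ a,b\in F,\ \tau\in X).
\end{equation}
This is possible because each of these traces is linear in the last unitary chosen, or in its adjoint. Let $L_j$ be the set of $l$ such that $q_l$ lies under the support of some $w_{jii'}$. Put $z_j=\sum_{l\in L_j}v_l$, which is a partial isometry.

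By \eqref{eq:cross}, $|\tau(z_ja)|<\delta$, and the terms with $l\ne l'$ contribute at most $\delta$ to each of the two quadratic expressions. We turn to the diagonal terms. First,
$$
\sum_{l\in L_j}\tau(v_lav_lb)=\sum_{l\in L_j}\tau\big(u_l(q_lawq_l)u_l(q_lbwq_l)\big)
\approx_{3\delta}\sum_{l\in L_j}\lambda_l'(aw)\lambda_l'(bw)\tau(u_l^2)=0.
$$
Second, each $v_l$ lies in some $e_i\cM e_{i'}$, and the maps $y\mapsto\sum_lv_l^*yv_l$ and $y\mapsto\sum_lv_lyv_l^*$ are contractive. Hence
$$
\sum_{l\in L_j}\tau(v_l^*av_lb)\approx_{3\delta}\sum_{i,i'}\lambda_i(a)\lambda_{i'}(b)\,\tau(c_{jii'}).
$$
For $a\in F$ we have $\lim_{\cU}\sup_\sigma|\sigma(a)-\sum_i\lambda_i(a)\sigma(e_{i,n})|\le\delta$. So if $\tau=\lim_{\cU}\tau_n$, the right-hand side above is within $3\delta$ of $\lim_{\cU}\int\rho_j(\sigma)\sigma(a)\sigma(b)\,d\mu_{\tau_n,n}(\sigma)$.

All four estimates thus hold in the limit, with error at most $7\delta$, for every sequence $(\tau_n)$. Lift the $z_j$ to sequences of contractions. For $\cU$-almost all $n$, the $n$-th terms and the measures $\mu_{\tau,n}$ are as required.
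\end{proof}

\begin{lemma}\label{lem:y}
Let $(\theta_{1,\sigma}),\ldots,(\theta_{n,\sigma})$ be fields. There is $C\ge1$ with the following property. For every finite $F\subset A$ and $\epsilon>0$ there are self-adjoint $y_1,\ldots,y_n\in A$ of norm at most $C$ and finitely supported probability measures $\mu_\tau$ on $T(A)$ such that, for all $\tau\in T(A)$ and $a,b\in F$,
$$
\tau(a)\approx_\epsilon\int\sigma(a)\,d\mu_\tau,\qquad
\tau(y_ia)\approx_\epsilon0,\qquad
\tau(y_iay_{i'}b)\approx_\epsilon\delta_{ii'}\int\sigma(\theta_{i,\sigma}(a)b)\,d\mu_\tau.
$$
\end{lemma}

\begin{proof}
Let the $i$-th field be given by weights $\rho_{ij}$ and tensors $\zeta_{ij}=\sum_kc_{ijk}\otimes d_{ijk}$. Apply Lemma~\ref{lem:z} to the functions $\rho_{ij}/n$, with a large enough self-adjoint finite set and a small enough tolerance. This gives contractions $z_{ij}$. Put
$$
v_i=\sqrt n\sum_{j,k}c_{ijk}z_{ij}d_{ijk},\qquad y_i=(v_i+v_i^*)/\sqrt2.
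$$
The norms of these elements are bounded in terms of the fields alone. Up to arbitrarily small errors, $\tau(v_ia)$ and $\tau(v_iav_{i'}b)$ vanish, as do the same expressions in $v_i^*,v_{i'}^*$, while
$$
\tau(v_i^*av_{i'}b)=\tau(v_{i'}bv_i^*a)\approx\delta_{ii'}\int\sum_j\rho_{ij}(\sigma)\,\sigma(\Lambda_{\zeta_{ij},\sigma}(a)b)\,d\mu_\tau.
$$
Expanding $\tau(y_iay_{i'}b)$ proves the lemma.
\end{proof}

\subsection{A central limit argument}

\begin{proof}[Proof of Proposition \ref{prop:tracial}]
Let $B_0\subseteq B$ be a countable dense unital subring invariant under all the $\eta_i$. Let $\cW$ be the set of formal monomials with coefficients in $B_0$. Write $\cW$ as an increasing union of finite sets $\cW_n$ whose elements have degree at most $n$ and involve only $s_1,\ldots,s_n$. Below, $K$ denotes constants that depend only on the monomial under consideration.

For each $n$, Lemma~\ref{lem:field} gives fields $(\theta_{i,\sigma})$, $i\le n$, that approximate $\eta_i$ to within $1/n$ on the first $n$ elements of $B_0$. Let $V_n\subseteq B$ be a finite-dimensional subspace containing $1$ and all their ranges. Let $C$ be the constant of Lemma~\ref{lem:y}, and choose an integer $N\ge n^2C^{2n}$. We suppress the dependence of these objects on $n$.

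Define $n$-tuples of self-adjoint elements of $A$ by
$$
x^0=0,\qquad x^{k+1}=x^k+N^{-1/2}y^k\qquad(0\le k<N),
$$
where $y^k$ and measures $\mu^k_\tau$ are supplied by Lemma~\ref{lem:y}, with $F$ and $\epsilon$ chosen as follows. Let $u\in\cW_n$ have degree $d$, let $a$ be a contraction in $V_n$, and expand $\tau(u(x^{k+1})a)$ in powers of $y^k$. The terms of order one and two are of the kind controlled by Lemma~\ref{lem:y}. Since $\cW_n$ is finite and $V_n$ is finite-dimensional, we can choose $F$ and $\epsilon$ so that, for all such $u,a$ and all $\tau\in T(A)$,
\begin{multline}\label{eq:step}
\tau(u(x^{k+1})a)-\tau(u(x^k)a)\\
=\frac1N\sum_{u=u_1s_iu_2s_iu_3}\int\sigma\big(\theta_{i,\sigma}(u_2(x^k))\,u_3(x^k)\,a\,u_1(x^k)\big)\,d\mu^k_\tau(\sigma)+R,
\end{multline}
where $R$ is within $1/(nN)$ of the sum of the terms of order at least three. By H\"older's inequality and the choice of $N$,
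\begin{equation}\label{eq:R}
|R|\le\frac K{nN}\Big(1+\max_i\|x_i^k\|_{d,\tau}^{\,d}\Big),
\end{equation}
the maximum being over the letters of $u$. We also require that
\begin{equation}\label{eq:bary}
\tau(E(u)a)\approx_{1/n}\int\sigma(E(u)a)\,d\mu^k_\tau(\sigma).
\end{equation}

\emph{Step 1: the moments are bounded.}
For self-adjoint $x\in A$, the form $(f,g)\mapsto\sigma(\theta_{i,\sigma}(f(x))g(x))$ is given by a positive measure on $\mathbb R^2$. Both of its marginals are at most twice the distribution of $x$. By Young's inequality,
$$
|\sigma(\theta_{i,\sigma}(x^r)x^{r'})|\le2\sigma(|x|^{r+r'}).
$$
Let $q$ be even, suppose that $s_i^q\in\cW_n$, and put $m_k=\sup_\tau\tau((x_i^k)^q)$. Then \eqref{eq:step} and \eqref{eq:R}, with $u=s_i^q$ and $a=1$, give $m_{k+1}\le m_k+K(1+m_k)/N$. Hence $1+m_k\le e^K$ for all $k\le N$.

Consequently, for each $u\in\cW$ and $q<\infty$, the norms $\|u(x^k)\|_{q,\tau}$ are bounded uniformly in $k$, $\tau$ and all large $n$. In particular $|R|\le K/(nN)$ for large $n$.

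\emph{Step 2: the moments converge.}
For $u$ of degree $d$, put $E_t(u)=t^{d/2}E(u)$. This is a polynomial in $t$, since $E(u)=0$ for odd $d$. Set
$$
\Delta_n(u)=\sup\Big\{\big|\tau\big((u(x^k)-E_{k/N}(u))a\big)\big|:\ k\le N,\ \tau\in T(A),\ a\in V_n,\ \|a\|\le1\Big\}.
$$
We claim that $\Delta_n(u)\to0$ for every $u\in\cW$, and argue by induction on $d$. The case $d=0$ is trivial.

Consider one term of \eqref{eq:step}. Put $t=k/N$ and
$$
D=\theta_{i,\sigma}(u_2(x^k))-\eta_i(E_t(u_2)).
$$
The map $\theta_{i,\sigma}$ is $\sigma$-symmetric, and it sends contractions of $A$ to elements of $V_n$ of norm at most $2$. By duality,
$$
\|D\|_{1,\sigma}\le2\Delta_n(u_2)+\|\theta_{i,\sigma}(E(u_2))-\eta_i(E(u_2))\|_{1,\sigma}=o(1).
$$
Here and below, $o(1)$ is uniform in $k$, $a$ and the traces. By Step 1, $\|D\|_{2,\sigma}$ and $\|u_3(x^k)au_1(x^k)\|_{4,\sigma}$ are bounded. Since $\|D\|_{4/3,\sigma}^2\le\|D\|_{1,\sigma}\|D\|_{2,\sigma}$, H\"older's inequality shows that the integrand in \eqref{eq:step} equals
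$$
t^{\deg(u_2)/2}\,\sigma(u'(x^k)a)+o(1),\qquad\text{where }u'=u_1\eta_i(E(u_2))u_3\in\cW.
$$
The induction hypothesis applies to $u'$, so the integrand is $t^{d/2-1}\sigma(E(u')a)+o(1)$. By \eqref{eq:bary} and \eqref{eq:recursion}, the right-hand side of \eqref{eq:step} is
$$
\frac1N\Big(\tau\big(\tfrac{\partial}{\partial t}E_t(u)\,a\big)+o(1)\Big).
$$
Summing over $k$ gives a Riemann sum, and the claim follows.

\emph{Step 3: truncation.}
Let $x_{i,n}$ be the element $x_i^N$ obtained at stage $n$ (and $0$ if $i>n$). By Step 2, $\tau(u(x_{1,n},x_{2,n},\ldots))\to\tau(E(u))$ uniformly in $\tau\in T(A)$, for each $u\in\cW$. Let $f(t)=\max(-3,\min(t,3))$. For $2m\ge q$ we have $|t-f(t)|^q\le3^{q-2m}t^{2m}$. Since $\|s_i\|\le2$,
$$
\limsup_n\,\sup_\tau\|x_{i,n}-f(x_{i,n})\|_{q,\tau}^q\le3^{q-2m}2^{2m},
$$
and this tends to $0$ as $m\to\infty$. By H\"older's inequality, the elements $x_i=(f(x_{i,n}))_n\in\cM$ satisfy $\tau(u(x))=\tau(E(u))$ for all $\tau\in X$ and $u\in\cW$. By continuity the same holds for all polynomials $p$ with coefficients in $B$. Thus
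$$
\|p(x)\|=\sup_{\tau\in X}\lim_m\tau\big((p^*p)^m(x)\big)^{1/2m}\le\|p(s)\|,
$$
and $s_i\mapsto x_i$ defines $\iota$. It is injective because $\tau\circ E$ is faithful.
\end{proof}

\section{Part II}

Let $\cD=\cD(B,\cS)$, and let $t$ denote the identity function on $[0,1]$. By Propositions~\ref{prop:tracial} and~\ref{prop:cone}, there is a unital $*$-homomorphism $\Theta\colon\cD\to A^{\cU}$ fixing $B$ with $\pi\circ\Theta=\iota\circ\ev_1$. The element $e=\Theta(1-t^2)$ lies in $J$ and commutes with $\Theta(\cD)$.

\begin{lemma}\label{lem:pure}
Let $\varphi$ be a pure state of $\cS$, let $\Sigma\subset\cD$ and $G\subset J$ be finite, and let $\epsilon>0$. There is $v\in J$ such that $G^*\Theta(\cD)v=0$ and
$$
\|v^*\Theta(f)v-\varphi(f(1))e\|<\epsilon,\qquad f\in\Sigma.
$$
\end{lemma}

\begin{proof}
The state $\varphi\circ\ev_1$ of $\cD$ is pure. By excision \cite[Proposition~2.2]{AAP} and functional calculus, there are positive contractions $d,d'\in\cD$ with $dd'=d'$, $d'(1)\ne0$, and $\|d(f-\varphi(f(1)))d\|<\epsilon/2$ for $f\in\Sigma$. Choose a positive contraction $h\in J$ that commutes with $\Theta(\cD)$ and acts as a unit on $G$. Put $c=(1-h)\Theta(d')$. Then $G^*\Theta(\cD)c=0$ and $\Theta(d)c=c$.

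For $\tau\in X$ we have $\tau(c)=\tau(E(d'(1)))$. Since $E$ is faithful on $\cS$ and $A$ is simple, there is $\gamma>0$ such that $\tau(c)>2\gamma$ for all $\tau\in X$. Let $\delta>0$, and represent $c$ and $e$ by sequences of positive contractions. For $\cU$-almost all $n$,
$$
d_\tau((e_n-\delta/2)_+)<\gamma\le d_\tau((c_n-\gamma)_+),\qquad\tau\in T(A).
$$
Strict comparison in each coordinate gives $v\in\overline{cA^{\cU}}$ with $v^*v=(e-\delta)_+$. Then $v\in J$, $G^*\Theta(\cD)v=0$ and $\Theta(d)v=v$. The required estimate holds once $\delta$ is small.
\end{proof}

\begin{lemma}\label{lem:r}
There are $r_1,r_2,\ldots\in J$ such that
$$
r_i^*\Theta(f)r_j=\delta_{ij}\,\eta_i(E(f(1)))\,e,\qquad f\in\cD.
$$
\end{lemma}

\begin{proof}
The nuclear map $\eta_i\circ E\colon\cS\to B$ is a point-norm limit of finite sums of maps of the form
\begin{equation}\label{eq:elementary}
y\mapsto\sum_{k,l}\varphi(y_k^*yy_l)\,b_k^*b_l,
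\end{equation}
where $\varphi$ is a pure state of $\cS$, $y_k\in\cS$ and $b_k\in B$. Indeed, a cp map $M_n\to B$ is a finite sum of maps $(\alpha_{kl})\mapsto\sum\alpha_{kl}b_k^*b_l$. A cp map $\cS\to M_n$ corresponds to a positive functional on $M_n(\cS)$, and we approximate this by positive combinations of pure states.

Given a map \eqref{eq:elementary}, take $v$ from Lemma~\ref{lem:pure} and put $r=\sum_l\Theta(ty_l)vb_l$. On any given finite set of $f$, we can make $r^*\Theta(f)r$ as close as we like to $e$ times the value of \eqref{eq:elementary} at $f(1)$. If finitely many such maps are given, choose the elements $v$ one after another, placing the earlier ones in $G$. Then all cross terms vanish.

Taking sums, we can solve any finitely many of the required equations approximately, with $\|r_i\|\le2$. Kirchberg's $\epsilon$-test \cite{kirchberg} gives an exact solution in $A^{\cU}$. It lies in $J$ because $r_i^*r_i=\eta_i(1)e$.
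\end{proof}

\section{Part III}

Let $\widetilde\cD=\cD(B,\cT)\supseteq\cD$, and define cp maps on $\widetilde\cD$ by
$$
\widetilde\psi_i(f)=(1-t^2)\,\eta_i(E(f(1))).
$$
They take values in $\cD$. Let $\psi_i\colon\cD\to\cD$ be their restrictions, and denote the creation operators of $\cT_{\widetilde\psi}$ by $\lambda_i$.

The Fock module of $\psi=(\psi_i)$ embeds isometrically in that of $\widetilde\psi$. Its image is invariant under $\cD$, $\lambda_i$ and $\lambda_i^*$, and these act on it as in the Fock representation of $\cT_\psi$. The canonical map $\cT_\psi\to\cT_{\widetilde\psi}$ is therefore injective, and we identify $\cT_\psi$ with $C^*(\cD,\lambda_1,\lambda_2,\ldots)$. By Lemma~\ref{lem:r} and the universal property, $\Theta$ extends to a $*$-homomorphism $\Psi\colon\cT_\psi\to A^{\cU}$ with $\Psi(\lambda_i)=r_i$.

\begin{lemma}\label{lem:W}
There is a $*$-homomorphism $\cS\to\cT_\psi$ fixing $B$ and sending $s_i$ to $ts_i+\lambda_i+\lambda_i^*$.
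\end{lemma}

\begin{proof}
Put $W_i=t\ell_i+\lambda_i\in\cT_{\widetilde\psi}$. For $b\in B$, the element $y=(t\ell_i)^*b\lambda_j$ is zero, because
$$
y^*y=(1-t^2)\,\eta_j(E(b^*\ell_i\ell_i^*b))=0.
$$
Hence $W_i^*bW_j=\delta_{ij}\big(t^2\eta_i(b)+(1-t^2)\eta_i(b)\big)=\delta_{ij}\eta_i(b)$. These are the relations \eqref{eq:toeplitz}, so $\ell_i\mapsto W_i$ defines a $*$-homomorphism $\cT\to\cT_{\widetilde\psi}$ fixing $B$. It sends $s_i$ to $ts_i+\lambda_i+\lambda_i^*$, which lies in $\cT_\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
Let $\Xi$ be the composition of the map from Lemma~\ref{lem:W} with $\Psi$. It fixes $B$, and $\Xi(s_i)=\Theta(ts_i)+r_i+r_i^*$. Since $r_i\in J$, we have $\pi\circ\Xi=\iota$. So $\Xi$ is injective and $\tau\circ\Xi=\tau\circ E$ for $\tau\in X$.

If $A$ is separable and exact, it follows from this and Lemma~\ref{lem:tempered} that symmetric nuclear maps on $A$ are weakly selfless. Conversely, let $\phi$ be weakly selfless. Every $\tau\in T(A)$ extends to a trace $\tau'$ on $C^*(A,s_1,s_2,\ldots)$ by way of the ultrapower. By \eqref{eq:average},
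$$
\tau(\phi(a)b)=\lim_m\frac1m\sum_{i\le m}\tau'(s_ias_ib)=\lim_m\frac1m\sum_{i\le m}\tau'(as_ibs_i)=\tau(a\phi(b)).\qedhere
$$
\end{proof}

\section{Part IV}

In this part $A$ is separable and $B=A$.

\subsection{Diagonal maps}
Let $F\subset A$ be a finite set of self-adjoint elements. Call $d\in A_+$ \emph{$(F,\epsilon)$-thin} if its support projection $p\in A^{**}$ satisfies $\|p(a-\lambda(a))p\|\le\epsilon$ for all $a\in F$ and some real scalars $\lambda(a)$. Every positive element of $\overline{dAd}$ is then thin with the same scalars. If $d_1,\ldots,d_r$ are $(F,\epsilon)$-thin, with scalars $\lambda_j(a)$, then
\begin{equation}\label{eq:thin}
\Big\|\sum_jd_j^{1/2}ad_j^{1/2}-\sum_j\lambda_j(a)d_j\Big\|\le\epsilon\Big\|\sum_jd_j\Big\|,\qquad a\in F.
\end{equation}

\begin{lemma}\label{lem:thin}
Every $h\in A_+$ is a norm limit of finite sums of $(F,\epsilon)$-thin elements of $\overline{hAh}$.
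\end{lemma}

\begin{proof}
Since thinness is hereditary, we may assume that $F=\{a\}$. Put $H=\overline{hAh}$, and choose $0<\delta<1$ with $2\delta/(1-\delta)\le\epsilon$. If the lemma fails, there is a bounded self-adjoint functional $f$ on $H$ with $f(h)>0$ and $f(d)\le0$ for all thin $d\in H$. There is then a projection $q\in H^{**}$ with $f(q)>0$. Replacing $q$ by a spectral projection of $qaq$, we may assume that $\|q(a-\lambda)q\|\le\delta$ for some real $\lambda$.

Let $y$ run through a net of positive contractions in $H$ converging strongly to $q$, and put
$$
c=y(a-\lambda)y,\qquad m=1-y^2+(|c|-\delta)_+,\qquad z=(1-m/\delta)_+,\qquad d=yz^2y\in H.
$$
Then $m\to1-q$ strongly, so $z\to q$ and $d\to q$ strongly. In the universal representation, a vector $\xi$ in the range of $z$ satisfies $\langle m\xi,\xi\rangle\le\delta\|\xi\|^2$. Hence $\|y\xi\|^2\ge(1-\delta)\|\xi\|^2$ and $|\langle(a-\lambda)y\xi,y\xi\rangle|\le2\delta\|\xi\|^2$. The vectors $y\xi$ are dense in the support of $d$, so $d$ is thin. Thus $f(q)=\lim f(d)\le0$, a contradiction.
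\end{proof}

Call a cp map $\eta\colon A\to A$ \emph{diagonal} if for all $F$ and $\epsilon$ there are $(F,\epsilon)$-thin elements $d_1,\ldots,d_r$ such that $\|\eta(a)-\sum_jd_j^{1/2}ad_j^{1/2}\|\le\epsilon$ for $a\in F$.

\begin{lemma}\label{lem:diagonal}
\leavevmode
\begin{enumerate}[(i)]
\item Diagonal maps are tempered.
\item For every invertible $h\in A_+$ there is a diagonal map $\eta$ with $\eta(1)=h$.
\item For every self-adjoint $g\in A$ and $\epsilon>0$ there is a unital diagonal map $\eta$ with $\|\eta(g)-g\|<\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A diagonal map is a limit of symmetric maps, so it is symmetric. Fix $\sigma\in T(A)$. If $d\neq0$ is $(F,\epsilon)$-thin, then $|\sigma(da)/\sigma(d)-\lambda(a)|\le\epsilon$ for $a\in F$. By \eqref{eq:thin}, a diagonal map is therefore a point-norm limit of maps $a\mapsto\sum_j\sigma(d_ja)d_j/\sigma(d_j)$. These factor through $\C^r$ and are $\sigma$-symmetric. Their functionals $\sum_j\sigma(d_ja)\sigma(d_jb)/\sigma(d_j)$ are min-continuous. We conclude as in the proof of Lemma~\ref{lem:tempered}.

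(ii) Let $F_n\ni1$ be increasing finite sets of self-adjoint contractions, with union dense among all such. Let $\epsilon_n\le1$ be decreasing and summable. We construct decompositions
$$
h=r_n+\sum_jd_{n,j},\qquad 0\le r_n\le\epsilon_n,
$$
where the $d_{n,j}$ are $(F_n,\epsilon_n)$-thin. Given the $n$-th one, use Lemma~\ref{lem:thin} to approximate each summand, including $r_n$, by a sum of $(F_{n+1},\epsilon_{n+1})$-thin elements of its hereditary subalgebra. Since $h$ is invertible, we can shrink these elements slightly so that their total is at most $h$, while the errors still add up to at most $\epsilon_{n+1}$. This gives the next decomposition. The first is obtained from $h$ in the same way.

Put $\Phi_n(a)=\sum_jd_{n,j}^{1/2}ad_{n,j}^{1/2}$. The elements approximating $d_{n,j}$ are $(F_n,\epsilon_n)$-thin with the same scalars as $d_{n,j}$. So \eqref{eq:thin} gives
$$
\|\Phi_{n+1}(a)-\Phi_n(a)\|\le(2\|h\|+4)\epsilon_n,\qquad a\in F_n.
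$$
The $\Phi_n$ thus converge point-norm to a diagonal map $\eta$ with $\eta(1)=h$.

(iii) We may assume that $\|g\|\le1$. Run the construction with $h=1$, $F_1=\{1,g\}$ and $6\sum_n\epsilon_n<\epsilon$, starting from a fine partition of unity $(d_{1,j})$ in $C^*(1,g)$. Then $\Phi_1(g)=g$.
\end{proof}

\subsection{Generic maps are selfless}
Let $\cC$ be the point-norm closure of the set of finite sums of maps $\Gamma^\dagger\eta\Gamma$, with $\eta$ diagonal and $\Gamma$ inner. Let $\cK$ be the set of unital maps in $\cC$. It is a nonempty Polish space in the point-norm topology. All maps in $\cC$ are tempered, by Lemmas~\ref{lem:tempered} and~\ref{lem:diagonal}.

Nearly unital maps can be corrected. Suppose that $\psi\in\cC$ and $\|\psi(1)-1\|\le\delta$, where $0<\delta<1$. Lemma~\ref{lem:diagonal}(ii) gives a diagonal map $\kappa$ such that
\begin{equation}\label{eq:unital}
(1-\delta)\psi+\kappa\in\cK,\qquad\|\kappa\|\le2\delta.
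\end{equation}

\begin{lemma}\label{lem:cubes}
The finite sums $\sum_\alpha\Gamma_\alpha^\dagger\eta_\alpha^3\Gamma_\alpha$, with $\eta_\alpha$ unital and diagonal and $\Gamma_\alpha$ inner, form a dense subset of $\cC$.
\end{lemma}

\begin{proof}
A diagonal map $\eta$ is a limit of inner maps $\Phi=\Phi^\dagger$. So $\eta^3=\lim\Phi\eta\Phi$, and the sums in question lie in $\cC$.

For density, it suffices to approximate a diagonal map $\eta$ on a finite set $F\ni1$ of self-adjoint elements. Take $(F,\epsilon)$-thin $d_j$ as in the definition, and put $\Gamma_j(a)=d_j^{1/4}ad_j^{1/4}$. For $a\in F$,
$$
-\epsilon d_j^{1/2}\le\Gamma_j(a)-\lambda_j(a)d_j^{1/2}\le\epsilon d_j^{1/2}.
$$
By Lemma~\ref{lem:diagonal}(iii), choose unital diagonal maps $\eta_j$ that move $d_j^{1/2}$ as little as we like. Then $\sum_j\Gamma_j\eta_j^3\Gamma_j(a)$ is within $\epsilon(1+\|\sum_jd_j\|)$ of $\sum_j\lambda_j(a)d_j$. By \eqref{eq:thin}, it is close to $\eta(a)$.
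\end{proof}

\begin{proposition}\label{prop:generic}
The selfless maps in $\cK$ contain a dense $G_\delta$ subset of $\cK$.
\end{proposition}

\begin{proof}
Let $p$ be a polynomial in one self-adjoint variable $s$ with coefficients in $A$. For a ucp map $\phi$, let $\|p\|_\phi$ and $E_\phi(p)$ be its norm and expectation in $\cS_\phi$. The moment formula shows that $\phi\mapsto E_\phi(p)$ is continuous. By cyclicity of the vacuum, $\|p\|_\phi^2$ is the supremum of $\|E_\phi(q^*p^*pq)\|/\|E_\phi(q^*q)\|$ over the polynomials $q$ with $E_\phi(q^*q)\ne0$. So $\phi\mapsto\|p\|_\phi$ is lower semicontinuous.

Let $p_1=s,p_2,p_3,\ldots$ list the polynomials with coefficients in a countable dense unital subring of $A$. Let $\cO_n$ be the set of $\phi\in\cK$ for which some self-adjoint $x\in A$ satisfies
$$
\|p_k(x)\|<\|p_k\|_\phi+\tfrac1n,\qquad
\|\phi(p_k(x))-\phi(E_\phi(p_k))\|<\tfrac1n\qquad(k\le n).
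$$
This set is open. If $\phi\in\bigcap_n\cO_n$, with witnesses $x_n$, then $s\mapsto(x_n)$ defines a $*$-homomorphism $\cS_\phi\to A^{\cU}$ showing that $\phi$ is selfless. By Baire's theorem, it remains to prove that each $\cO_n$ is dense.

Fix $n$ and a nonempty open set $\cV\subseteq\cK$. Let $L$ bound $\|p_k\|_\phi$ for all $k\le n$ and all ucp maps $\phi$. By Lemma~\ref{lem:cubes} and \eqref{eq:unital}, $\cV$ contains a map
$$
\phi=\kappa+\sum_\alpha\Gamma_\alpha^\dagger\eta_\alpha^3\Gamma_\alpha,
\qquad\text{with $\kappa$ diagonal and }2L\|\kappa\|<\tfrac1n.
$$
Apply Theorem~\ref{thm:cov} to a sequence of covariances consisting of $\phi$ and infinitely many copies of each $\eta_\alpha$. Use \eqref{eq:average} with $m=1,2,\ldots$ and pass to coordinates. We obtain a bounded sequence of self-adjoint $x_m\in A$ and inner maps $\Phi_{\alpha,m}=\Phi_{\alpha,m}^\dagger$ such that, for every polynomial $p$,
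$$
\limsup_m\|p(x_m)\|\le\|p\|_\phi,\qquad\Phi_{\alpha,m}(p(x_m))\to\eta_\alpha(E_\phi(p)).
$$
(We first arrange this for the $p_k$. The general case follows because $\Phi_{\alpha,m}(1)\to1$.) Put
$$
\psi_m=\kappa+\sum_\alpha\Gamma_\alpha^\dagger\,\Phi_{\alpha,m}\,\eta_\alpha\,\Phi_{\alpha,m}\,\Gamma_\alpha\in\cC.
$$
Since $\Gamma_\alpha(p)$ is a polynomial with expectation $\Gamma_\alpha(E_\phi(p))$, we have
$$
(\psi_m-\kappa)(p(x_m))\to(\phi-\kappa)(E_\phi(p)).
$$
Taking $p$ constant shows that $\psi_m\to\phi$. By \eqref{eq:unital}, there are $\phi_m\in\cK$ with $\|\phi_m-\psi_m\|\to0$. Then $\phi_m\to\phi$, and for $k\le n$,
\begin{gather*}
\limsup_m\|p_k(x_m)\|\le\|p_k\|_\phi\le\liminf_m\|p_k\|_{\phi_m},\\
\limsup_m\|\phi_m(p_k(x_m))-\phi_m(E_{\phi_m}(p_k))\|\le2L\|\kappa\|<\tfrac1n.
\end{gather*}
Hence $\phi_m\in\cO_n\cap\cV$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
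Assume (i). If $T(A)\ne\varnothing$, then (ii) follows from Proposition~\ref{prop:generic}. Otherwise $A$ is purely infinite, and any state on $A$ is selfless \cite{ozawa}. The implication (ii)$\Rightarrow$(iii) is \cite[Theorem~3.8]{GJKEPR}.

For (iii)$\Rightarrow$(i) we use \cite[Theorem~1.1]{GR}. It states that a unital C*-algebra is pure, and its lower semicontinuous $2$-quasitraces are traces, provided that it has a weakly selfless ucp map sending approximate units of each closed ideal to approximate units of that ideal. The condition on ideals is automatic for simple algebras.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Z}]
The map $\id_B$ is tempered by Lemma~\ref{lem:tempered}. For $\eta_i=\id_B$ we have $\cS_\eta=B\otimes S$, where $S$ is generated by $1$ and a free sequence of scalar semicircular elements. By Theorem~\ref{thm:cov}, $S$ embeds unitally in $B'\cap A^{\cU}$. Functional calculus gives free Haar unitaries in $S$, so $S$ contains $C_r^*(\mathbb F_\infty)$. The latter contains $\cZ$ unitally \cite[Section~6.3]{nccw}.
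\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tensor}]
By Theorem~\ref{thm:main}, there is a weakly selfless ucp map $\phi$ on $A$. The semicircular algebra of $\phi\otimes\id_C$ is the minimal tensor product of that of $\phi$ with $C$. Since $C$ is exact, there is a canonical $*$-homomorphism $A^{\cU}\otimes C\to(A\otimes C)^{\cU}$. So $\phi\otimes\id_C$ is weakly selfless.

As $A$ is simple and $C$ is exact, every closed ideal of $A\otimes C$ has the form $A\otimes I$ \cite[Section~2]{BK}. Let $(e_\lambda)$ be an approximate unit of $A\otimes I$, and let $c\in I$. Then
$$
(1\otimes c)\big(1-(\phi\otimes\id_C)(e_\lambda)\big)=(\phi\otimes\id_C)\big((1\otimes c)(1-e_\lambda)\big)\to0.
$$
Thus $\phi\otimes\id_C$ preserves approximate units of ideals, and \cite[Theorem~1.1]{GR} applies.
\end{proof}

\end{document}
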